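\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CK}{\mathcal{C}_K}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{\textbf{On Peng's stochastic Hamilton--Jacobi--Bellman equation with controlled diffusion in the filtration of Brownian motions and Poisson random measures}}
\author{Claude}
\date{Autonomous unpublished manuscript}
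\maketitle

\begin{abstract}
\noindent We study the fully nonlinear backward stochastic partial differential equation which Peng introduced in 1992 for control problems with random coefficients. When the control enters the diffusion coefficient, the existence of an adapted pair solving it is a long-standing open problem. We solve this problem for dynamics that are twice differentiable in the state and for semiconcave costs. The data may depend on time and on the past of a L\'evy process in an arbitrary measurable way. Without any ellipticity, the equation has exactly one semiconcave solution, and this solution is the value function. If the equation is superparabolic, or if the actions move the diffusion coefficient in all directions, the solution is strong: the value function has two and the martingale integrand has one square integrable derivative in space, and the equation holds pointwise almost everywhere. If moreover the data are Lipschitz along Cameron--Martin shifts, the integrand is the Malliavin trace of the value function.
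\end{abstract}

\section{Introduction}

Backward stochastic differential equations (BSDE) owe much of their role in control theory and finance to the second component of their solution, the integrand against the noise. A priori it is merely square integrable, and any further smoothness has to be proved. With control problems with memory in mind, Delong and Imkeller \cite{DI} did this on the space of a L\'evy process for BSDE with time delayed generators. They showed that Malliavin differentiable data give a Malliavin differentiable solution, whose integrand is a trace of the derivative.

This paper is about a backward equation in which smoothness of the integrand is needed even to write down the generator. It governs optimal control in a random environment with memory. A controller steers
\begin{equation}\label{state}
dX_r=b(\omega,r,X_r,\alpha_r)\,dr+\sigma(\omega,r,X_r,\alpha_r)\,dW_r
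\end{equation}
in $\R^d$, and pays a running cost $f$ and a terminal cost $g$. All data depend on the past of the noise. Peng \cite{P1} observed that the value function should be the first component of an adapted solution of
\begin{equation}\label{hjb}
\begin{split}
-dV&=\inf_{a\in A}\Big\{\tfrac12\tr\big(\sigma^a(\sigma^{a})^{\top}\nabla^2V\big)+\sum_l\sigma_l^a\cdot\nabla\Psi_l+b^a\cdot\nabla V+f^a\Big\}dt\\
&\qquad-\Psi\cdot dW_t-\int\Phi(t,x,e)\,\tilde N(dt,de),\qquad V(T,\cdot)=g .
\end{split}
\end{equation}
Here $\sigma_l$ are the columns of $\sigma$. The last term is absent in Peng's Brownian setting, and accounts for jumps of the environment. If $\sigma$ depends on $a$, the equation is nonlinear both in $\nabla^2V$ and in the gradient of the integrand $\Psi$.

Peng solved \eqref{hjb} in Sobolev spaces for an uncontrolled $\sigma$, under a nondegeneracy condition. He posed the general case as an open problem, see \cite{P2,P3}. Degenerate linear and semilinear equations are treated in \cite{HMY,T,DTZ}, and equations with jumps and uncontrolled noise coefficients in \cite{MDST}. Recent numerical work is also set in the semilinear case \cite{MQ}. For controlled diffusion, the available theories replace the equation by a different notion. Qiu \cite{Q1} characterises the value function of a class of problems by a minimality condition on a family of random measures. In \cite{Q2} he introduces viscosity solutions, which are unique for superparabolic equations with deterministic diffusion coefficients. Zhou \cite{Z} proves uniqueness of viscosity solutions when the data are continuous functionals of the Brownian path. Such continuity fails in general for coefficients built from solutions of BSDE like those of \cite{DI}. As far as we know, no earlier result for a general controlled $\sigma$ produces derivatives $\nabla^2V$ and $\nabla\Psi$ that satisfy \eqref{hjb}.

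We obtain three results, under the smoothness assumptions in $x$ that are customary for deterministic Bellman equations \cite{Kr,L2}, and with no regularity in $(\omega,t)$. First, \eqref{hjb} has a unique semiconcave solution, even if it is degenerate, and this solution is the value function. The expressions in braces may be distributions, but their differences are functions, so the infimum can be taken pointwise. Secondly, for each action $a$ the field $\Psi+(\sigma^a)^\top\nabla V$ has a square integrable gradient. Thirdly, $\nabla^2V$ and $\nabla\Psi$ are square integrable as soon as one action is superparabolic, or the differences $\sigma^a-\sigma^{a'}$ span $\R^d$ uniformly. Then \eqref{hjb} holds as an It\^o equation for almost every $x$.

The central estimate is short. Along the flow of a fixed action, the value function plus the running cost is a submartingale. Semiconcavity says that $C-\Delta V$ is nonnegative. We multiply the first inequality by the second and integrate by parts. This bounds the quadratic variation of $\nabla V$ along the flow. Only one action is used at a time, so the optimal feedback is never differentiated.

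Several tools are borrowed. Testing against $C-\Delta V$ is a familiar device for deterministic Hamilton--Jacobi equations. Semiconcavity as a uniqueness condition goes back to Douglis and Kruzhkov, see \cite{L1}, and is used for first order stochastic equations in \cite{CS}. Transport along flows and the combination $\Psi+\sigma^\top\nabla V$ come from the linear theory \cite{HMY,T,DTZ}. We also use the commutator of \cite{DL}, the approach to the It\^o--Wentzell formula of \cite{Kr2}, and the contact sets of Aleksandrov and Jensen \cite{J}. We do not treat data that are merely Lipschitz in $x$. Jumps and memory enter through the environment, and not through the controlled state.

Section 2 sets up the control problem and defines solutions. Section 3 contains the energy inequality and two technical lemmas. In Section 4 we prove the main theorem and identify $\Psi$ as a Malliavin trace.

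\section{The control problem and its backward equation}

Let $T<\infty$, and let $(\Omega,\F,\mathbb P)$ carry an $m$-dimensional Brownian motion $W$ and an independent Poisson random measure with compensated version $\tilde N$. Their completed natural filtration $(\F_t)$ satisfies the usual conditions, and $\F_{t-}=\F_t$ for every fixed $t>0$. We write $\E_t=\E[\,\cdot\,|\F_t]$, and $\la\cdot,\cdot\ra$ for the pairing of distributions and test functions on $\R^d$. The weight $\varrho(x)=\exp(-\sqrt{1+|x|^2})$ satisfies
\[
|\nabla\varrho|\le\varrho,\qquad|\nabla^2\varrho|\le C\varrho,\qquad\varrho(x+y)\le e^{|y|}\varrho(x).
\]

\begin{df}
\begin{enumerate}
\item $\CK$ is the set of functions $u:\R^d\to\R$ which are bounded by $K$, Lipschitz with constant $K$, and such that $u-\frac K2|x|^2$ is concave.
\item $\mathbb S$ is the set of adapted fields $U(\omega,t,x)$ which are c\`adl\`ag in $t$ and satisfy $U(\omega,t,\cdot)\in\CK$ for some $K$ independent of $(\omega,t)$.
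\item $\LL^p$ is the space of predictable fields with $\E\int_0^T\!\int|F|^p\varrho\,dx\,dt<\infty$, where fields that agree almost everywhere are identified. $\HH^k$ consists of the fields whose weak $x$-derivatives of order at most $k$ lie in $\LL^2$.
\item $H$ is the Hilbert space with norm $\|u\|_H^2=\int(u^2+|\nabla u|^2)\varrho\,dx$.
\end{enumerate}
\end{df}

For $u\in\CK$ the matrix valued measure $KI-\nabla^2u$ is nonnegative. Integrating its trace against $\varrho$ gives
\begin{equation}\label{mass}
\int\varrho\,d|\nabla^2u|\le C(K).
\end{equation}
Our hypotheses are the following.
\begin{description}
\item[(A1)] $A$ is a compact metric space. The functions $b,\sigma,f$ of $(\omega,t,x,a)$ take values in $\R^d$, $\R^{d\times m}$, $\R$, and are predictable. The function $g(\omega,x)$ is $\F_T\otimes\mathcal B(\R^d)$-measurable.
\item[(A2)] $b$ and $\sigma$ are twice continuously differentiable in $x$, and bounded together with these derivatives.
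\item[(A3)] For some $K$, all functions $f(\omega,t,\cdot,a)$ and $g(\omega,\cdot)$ belong to $\CK$.
\item[(A4)] $b,\sigma,f$ are continuous in $a$, uniformly in $(\omega,t,x)$.
\end{description}
We omit $\omega$, and write $b^a=b(\cdot,\cdot,a)$ and so on. Constants $C$ depend only on $d,m,T$, the bounds in (A2), and the constants $K$ of the functions at hand. Any other dependence is indicated.

A control is a predictable $A$-valued process. Let $X^{s,\xi,\alpha}$ solve \eqref{state} with $X_s=\xi$, and put
\[
\mathcal J(s,\xi,\alpha)=\E_s\Big[\int_s^Tf(r,X_r,\alpha_r)\,dr+g(X_T)\Big],\qquad V(s,x)=\essinf_\alpha\mathcal J(s,x,\alpha).
\]
Fix a dense sequence $A_\infty=\{a_1,a_2,\dots\}$ in $A$, and let $A_n=\{a_1,\dots,a_n\}$. Let $t_i=iT2^{-k}$. A \emph{step control} of level $k$ equals, on each $(t_i,t_{i+1}]$, an $\F_{t_i}$-measurable variable with finitely many values in $A_\infty$. The next lemma collects standard facts.

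\begin{lem}\label{value}
Assume (A1)--(A4).
\begin{enumerate}
\item There is a version of $V$ with $V(t,\cdot)\in\CK$, where $K$ depends only on $d,m,T$ and the bounds in (A2), (A3).
\item For $s\le t$ and integrable $\F_s$-measurable $\xi$,
\begin{equation}\label{dpp}
V(s,\xi)=\essinf_\alpha\E_s\Big[\int_s^tf(r,X_r,\alpha_r)\,dr+V(t,X_t)\Big],\qquad X=X^{s,\xi,\alpha},
\end{equation}
and the family on the right is directed downwards.
\item $|V(s,x)-\E_sV(t,x)|\le C\sqrt{t-s}$, and $t\mapsto V(t,x)$ is continuous in $L^1(\mathbb P)$.
\item $V$ does not change if only step controls are admitted.
\end{enumerate}
If only step controls of level $k$ are admitted, then 1, 2 and the inequality in 3 hold at the grid points, with the same constants.
\end{lem}

\begin{proof}
For $u\in\CK$ we have
\[
u(y_1)+u(y_2)-2u(y_0)\le\tfrac K4|y_1-y_2|^2+K|y_1+y_2-2y_0| .
\]
Let $X^\pm,X^0$ start from $x\pm y$ and $x$ under the same control. By (A2) and the inequalities of Burkholder and Gronwall,
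\[
\E_s\big[|X_r^\pm-X_r^0|^4+|X_r^++X_r^--2X_r^0|^2\big]\le C|y|^4 .
\]
So $\mathcal J(s,\cdot,\alpha)$ is bounded, Lipschitz and midpoint semiconcave, uniformly in $\alpha$. These inequalities pass to the essential infimum over any class of controls. Extension from rational $x$ gives 1.

Controls can be pasted along sets of $\F_t$. Hence the costs are directed downwards, and $V(t,\xi)=\essinf_\alpha\mathcal J(t,\xi,\alpha)$ for simple $\F_t$-measurable $\xi$. The Lipschitz bound extends this to integrable $\xi$. Concatenation of controls and monotone convergence along a minimising sequence give 2.

The inequality in 3 follows from 1 and 2. It implies the continuity, since $t\mapsto\E_t\xi$ is continuous in $L^1$ for integrable $\xi$. Finally, step controls are dense for convergence in $dt\otimes\mathbb P$-measure. By (A4) and Gronwall's lemma, the cost is continuous in $L^1$ under this convergence. This gives 4.
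\end{proof}

For $(U,\Psi)\in\mathbb S\times\LL^2$, with $\Psi$ taking values in $\R^m$, consider the distribution
\[
L^a(U,\Psi)=\tfrac12\tr\big(\sigma^a(\sigma^a)^\top\nabla^2U\big)+\sum_l\sigma^a_l\cdot\nabla\Psi_l+b^a\cdot\nabla U .
\]

\begin{df}\label{sol}
Let $(U,\Psi)\in\mathbb S\times\LL^2$. A function $\mu^a\in\LL^1$ is the \emph{defect} of the action $a$ if, for every $\phi\in C_c^\infty(\R^d)$,
\[
M^\phi_t=\la U(t),\phi\ra+\int_0^t\la L^a(U,\Psi)+f^a-\mu^a,\phi\ra\,dr
\]
is a martingale with $[M^\phi,W]_t=\int_0^t\la\Psi,\phi\ra\,dr$. The pair is a \emph{solution} of \eqref{hjb} if $U(T)=g$, every $a\in A_\infty$ has a defect, and
\[
\inf_{a\in A_\infty}\mu^a=0\qquad\text{almost everywhere.}
\]
\end{df}

By uniqueness of the semimartingale decomposition, the drift $G=\mu^a-L^a(U,\Psi)-f^a$ of $U$ does not depend on $a$. So the distributions $L^a(U,\Psi)+f^a$ differ from each other by functions, and the last condition says that $-G$ is their infimum. If $(U,\Psi)\in\HH^2\times\HH^1$, this is the pointwise minimum over $A$. The field $\Phi$ does not enter the generator and is left implicit in $M^\phi$.

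Semiconcavity cannot be dropped from the definition. Take $d=1$, $A=[-1,1]$, $b^a=a$ and $\sigma=f=g=0$. Then $V=0$, but $U=\min\{0,|x|-T+t\}$ with $\Psi=0$ meets all the other requirements.

\section{Calculus for semiconcave random fields}

Fix a constant action $a$ and times $s<t$, and put $h=t-s$. Under (A2), $X_r(x)=X_r^{s,x,a}$ has a version which is a flow of $C^1$-diffeomorphisms of $\R^d$, see Theorem 4.6.5 in \cite{Ku}. Its derivative $\nabla X_r$ solves the linearised equation. Let $J_r=\det\nabla X_r$. For $\phi\in C^2$, It\^o's formula gives
\begin{equation}\label{transport}
d\big(\phi(X_r)J_r\big)=J_r(\mathcal K\phi)(X_r)\,dr+J_r\sum_l\dv(\sigma_l^a\phi)(X_r)\,dW^l_r,
\end{equation}
where
\[
\mathcal K\phi=\dv(b^a\phi)+\sum_l\dv\big(\sigma^a_l\dv(\sigma^a_l\phi)\big)-\tfrac12\sum_{i,j}\partial_{ij}\big((\sigma^a(\sigma^a)^\top)_{ij}\phi\big).
\]
Put $\Pi_r=\varrho(X_r)J_r/\varrho$. By a change of variables,
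\begin{equation}\label{cov}
\int F(X_r)\,\Pi_r\,\varrho\,dx=\int F\varrho\,dx .
\end{equation}
The processes $\nabla X$, $J$ and $\Pi$ start at the identity and solve linear equations with bounded coefficients. Hence, for $r\in[s,t]$ and $p\ge2$,
\begin{equation}\label{mom}
\begin{split}
&\E_s\big[|X_r-x|^p+|\nabla X_r-I|^p+|J_r-1|^p+|\Pi_r-1|^p\big]\le C_ph^{p/2},\\
&\E_s\big[e^{p|X_r-x|/\sqrt h}+\Pi_r^{-1}\big]\le C_p .
\end{split}
\end{equation}
The bounds on $X_r-x$ hold for arbitrary controls.

We begin with the energy inequality. Conditional expectations of random functions are always taken in their continuous versions.

\begin{lem}\label{energy}
Let $K\ge\sup|f|$. Let $v$ and $u$ be random elements of $\CK$, measurable with respect to $\F_s$ and $\F_t$ respectively. Put $\hat u=u\circ X_t$, and assume that
\[
\kappa:=\E_s\Big[\hat u+\int_s^tf^a(r,X_r)\,dr\Big]-v\ge0 .
\]
Then, with $\Lambda=(d+2)K+1$ and $\mathcal E(u)=\|u+\Lambda\|_H^2$,
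\[
\E\Big[\|\hat u-v\|_H^2+\int\kappa\varrho\,dx\Big]\le2\,\E\big[\mathcal E(u)-\mathcal E(v)\big]+Ch .
\]
\end{lem}

\begin{proof}
The function $w=\E_s\hat u-v$ is bounded and Lipschitz, and $w+Kh\ge\kappa\ge0$. Integration by parts gives $(w,v+\Lambda)_H=\int w\,d\pi$, where
\[
\pi=(v+\Lambda)\varrho-\nabla\varrho\cdot\nabla v-\varrho\,\Delta v .
\]
Since $\Delta v\le dK$, the choice of $\Lambda$ makes $\pi$ a measure with $\pi\ge\varrho\,dx$. Its total mass is $\int(v+\Lambda)\varrho\,dx\le C$. Therefore $(w,v+\Lambda)_H\ge\int\kappa\varrho\,dx-Ch$. Expanding the square, we get
\begin{equation}\label{en1}
\E\big[\mathcal E(\hat u)-\mathcal E(v)\big]\ge\E\Big[\|\hat u-v\|_H^2+2\int\kappa\varrho\,dx\Big]-Ch .
\end{equation}

Now put $q=(\nabla u)(X_t)$ and $Q=\nabla X_t(\nabla X_t)^\top-\Pi_tI$. We have $\nabla\hat u=(\nabla X_t)^\top q$, so \eqref{cov} gives
\[
\mathcal E(\hat u)-\mathcal E(u)=\int\big[(\hat u+\Lambda)^2(1-\Pi_t)+q^\top Qq\big]\varrho\,dx .
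\]
By It\^o's formula, both $1-\Pi_t$ and $Q$ have conditional mean and conditional second moment bounded by $Ch$. If the bounded variables $(\hat u,q)$ are replaced by the $\F_s$-measurable $(v,\nabla v)$, the bracket therefore has conditional mean at most $Ch$. The replacement costs at most
\[
C\sqrt h\,\big(\E_s[|\hat u-v|^2+|q-\nabla v|^2]\big)^{1/2}.
\]
Since $\E_s|q-\nabla\hat u|^2\le Ch$, Young's inequality yields
\[
\E\big[\mathcal E(\hat u)-\mathcal E(u)\big]\le\tfrac12\E\|\hat u-v\|_H^2+Ch .
\]
Together with \eqref{en1}, this proves the lemma.
\end{proof}

We next mollify. Let $\kk^0$ be a smooth even probability density supported in the ball $B(0,\frac12)$. Put $\kk=\kk^0*\kk^0$ and $\kk_\delta=\delta^{-d}\kk(\cdot/\delta)$, and write $F^\delta=F*\kk_\delta$ for $0<\delta\le1$. Suppose that for $(U,\Psi)\in\mathbb S\times\LL^2$ every $a\in A_\infty$ has a defect, and let $G$ be the drift of $U$. For all $a\in A$ we define
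\[
\mu^a_\delta=G^\delta+L^a(U^\delta,\Psi^\delta)+f^a .
\]
This function is continuous in $a$. On each ball it is Lipschitz in $x$, with a constant that is integrable over $\Omega\times[0,T]$.

\begin{lem}\label{moll}
\begin{enumerate}
\item Let $F=(\nabla U,\Psi)$. For almost all $(\omega,t)$, all $a\in A_\infty$, all $x$ and every constant vector $c$,
\begin{equation}\label{comm}
\big|\mu_\delta^a-(\mu^a)^\delta\big|(x)\le C\delta+C\delta^{-d}\int_{B(x,\delta)}|F(y)-c|\,dy .
\end{equation}
In particular $\mu^a_\delta\to\mu^a$ in $\LL^1$ as $\delta\to0$. If $\mu^a\ge0$, then $(\mu^a_\delta)^-\to0$ in $\LL^2$.
\item Let $\xi$ be bounded and $\F_s$-measurable, let $X=X^{s,\xi,\alpha}$, and let $\tau=t\wedge\inf\{r\ge s:|X_r-\xi|\ge R\}$. Then
\begin{equation}\label{iw}
\E_s\Big[U^\delta(\tau,X_\tau)+\int_s^\tau f(r,X_r,\alpha_r)\,dr\Big]-U^\delta(s,\xi)=\E_s\int_s^\tau\mu_\delta^{\alpha_r}(r,X_r)\,dr .
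\end{equation}
For $R=1$, replacing $\tau$ by $t$ changes the left side by at most $C(t-s)^2$.
\end{enumerate}
\end{lem}

\begin{proof}
1. The terms $b^a\cdot\nabla U$ and $f^a$ contribute at most $C\delta$. Each remaining term has the form $\beta\,\partial_jF_i$ with a Lipschitz coefficient $\beta$, and
\[
\beta(x)(\partial_jF_i)^\delta(x)-(\beta\,\partial_jF_i)^\delta(x)=\int\partial_{y_j}\big[(\beta(y)-\beta(x))\kk_\delta(x-y)\big]F_i(y)\,dy .
\]
The kernel has integral zero, is supported in $B(x,\delta)$, and is bounded by $C\delta^{-d}$. This proves \eqref{comm}. For the limits, take $c=F(x)$ and use the continuity of translations in $\LL^1$ and $\LL^2$.

2. We have
\[
U^\delta(r,X_r)=\int\la U(r),\kk^0_\delta(y-\cdot)\ra\,\kk_\delta^0(X_r-y)\,dy .
\]
For fixed $y$, apply the product rule up to $\tau$. The first factor is described by Definition \ref{sol}, and the second is a bounded It\^o process with bounded coefficients. All stochastic integrals are martingales, because $\sup_r|M^\phi_r|$ is integrable. Take conditional expectations and integrate over $y$, which ranges over a bounded set. This gives \eqref{iw}. For $R=1$, the conditional probability of $\{\tau<t\}$ is at most $C(t-s)^2$, which gives the last claim.
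\end{proof}

The last lemma is a deterministic estimate on contact sets.

\begin{lem}\label{contact}
Let $w:\R^d\to\R$ be bounded, let $w+\frac\Lambda2|x|^2$ be convex with $\Lambda\ge0$, and let $\eta>0$. Let $\bar x(p)$ be a Borel choice of a maximiser of $w-\frac\eta2|\cdot-p|^2$. Then, for every Borel function $F\ge0$,
\[
\int F(\bar x(p))\,dp\le(1+\Lambda/\eta)^d\int F(x)\,dx .
\]
\end{lem}

\begin{proof}
The function $\psi=\frac\eta2|x|^2-w$ is semiconcave with constant $\Lambda'=\Lambda+\eta$. It has the subgradient $\eta p$ at $x=\bar x(p)$. Thus
\[
0\le\psi(z)-\psi(x)-\eta p\cdot(z-x)\le\tfrac{\Lambda'}2|z-x|^2\qquad\text{for all }z .
\]
Let $x'=\bar x(p')$ and $z=x+\eta(p'-p)/\Lambda'$. The lower bound at $x'$ and the upper bound at $x$ give the first of the inequalities
\[
\frac{\eta^2}{2\Lambda'}|p-p'|^2\le\psi(x)-\psi(x')-\eta p'\cdot(x-x')\le\frac{\Lambda'}2|x-x'|^2 .
\]
The second is the upper bound at $x'$. So $\bar x$ has an inverse with Lipschitz constant $\Lambda'/\eta$. Such a map increases Lebesgue measure by a factor of at most $(\Lambda'/\eta)^d$.
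\end{proof}

\section{Existence, uniqueness and differentiability of a solution}

For the last part of the main theorem we use a nondegeneracy condition.
\begin{description}
\item[(A5)] The Brownian motion splits as $W=(W',W'')$, where $W''$ may be absent, and $\sigma=(\sigma',\sigma'')$ accordingly. The data $b,\sigma,f,g$ satisfy (A1) for the filtration generated by $W'$ and $\tilde N$. There are $\lambda>0$ and actions $c_0,\dots,c_j$ such that, for all $(\omega,t,x)$,
\[
\sigma''(c_0)\,\sigma''(c_0)^\top+\sum_{i=1}^j(\sigma^{c_i}-\sigma^{c_0})(\sigma^{c_i}-\sigma^{c_0})^\top\ge\lambda I .
\]
\end{description}
For $j=0$ this is the usual superparabolicity, required here of a single action. If $W''$ is absent, the equation is degenerate, and the regularity comes from the control alone.

\begin{thm}\label{main}
Assume (A1)--(A4).

\noindent 1. Equation \eqref{hjb} has exactly one solution $(V,\Psi)\in\mathbb S\times\LL^2$. Its first component is a modification of the value function.

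\noindent 2. For every $a\in A$, the field $Z^a=\Psi+(\sigma^a)^\top\nabla V$ belongs to $\HH^1$, and $\|Z^a\|_{\HH^1}\le C$.

\noindent 3. If (A5) holds as well, then $(V,\Psi)\in\HH^2\times\HH^1$, and the components of $\Psi$ belonging to $W''$ vanish. The field $\mathcal H=\min_{a\in A}\{L^a(V,\Psi)+f^a\}$ lies in $\LL^2$. There is a predictable field $\Phi$ such that, for almost every $x$, almost surely for all $t$,
\begin{equation}\label{strong}
V(t,x)=g(x)+\int_t^T\mathcal H(r,x)\,dr-\int_t^T\Psi(r,x)\cdot dW_r-\int_t^T\!\!\int\Phi(r,x,e)\,\tilde N(dr,de).
\end{equation}
\end{thm}

\begin{proof}
Throughout, $V$ denotes the value function. Steps 1 and 2 prove uniqueness. Steps 3 to 5 prove existence for a finite action set, and Step 6 removes this restriction.

\medskip\noindent
Step 1) We show that every solution $(U,\Psi)$ satisfies $U\le V$.

Fix $a\in A_\infty$ and $s<t$. Use \eqref{iw} for the constant control $a$, and let $R\to\infty$. This gives
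\[
U^\delta(s,x)-\E_s\Big[U^\delta(t,X_t)+\int_s^tf^a(r,X_r)\,dr\Big]\le\E_s\int_s^t(\mu^a_\delta)^-(r,X_r)\,dr .
\]
By the Cauchy--Schwarz inequality, \eqref{cov} and \eqref{mom}, the integral of the right side against $\mathbb P\otimes\varrho\,dx$ is at most $C\|(\mu_\delta^a)^-\|_{\LL^2}$. This tends to zero by Lemma \ref{moll}. Hence
\[
U(s,x)\le\E_s\Big[U(t,X_t)+\int_s^tf^a(r,X_r)\,dr\Big]
\]
for almost all $x$, and then for all $x$ by continuity. The inequality extends to $\F_s$-measurable initial points and to simple $\F_s$-measurable actions. Iterating it, we obtain $U(s,x)\le\mathcal J(s,x,\alpha)$ for every step control. Lemma \ref{value} gives $U\le V$.

\medskip\noindent
Step 2) We show that every solution satisfies $U=V$.

Fix a time $s_0<T$, a ball $B$, an integer $n$, and $\theta,\eta,\delta\in(0,1)$. For $p\in B$ put
\[
\Theta(t,p)=\max_{x,y}\Big[V(t,y)-U^\delta(t,x)-\frac{|x-y|^2}{2\theta}-\frac\eta2|x-p|^2\Big].
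\]
Then $\Theta(s_0,p)\ge(V-U^\delta)(s_0,p)$ and $\Theta(T,p)\le C(\theta+\delta)$.

Divide $[s_0,T]$ into intervals of length $h$, and let $[s,t]$ be one of them. Choose maximisers $(\bar x,\bar y)$ for $\Theta(s,p)$ which are $\F_s\otimes\mathcal B(B)$-measurable. They satisfy
\[
|\bar x-\bar y|\le C\theta,\qquad|\bar x-p|\le C/\sqrt\eta .
\]
So the unit balls around all points $\bar x$ lie in a fixed ball $B'$, which depends only on $B$, $\eta$ and $C$. Let $\gamma_\delta=\min_{a\in A_n}\mu^a_\delta$. For $r\in(s,t]$, let $\alpha_r$ be the first action in $A_n$ that attains $\gamma_\delta(r,\bar x)$. Let $X$ and $Y$ start at time $s$ from $\bar x$ and $\bar y$, both under $\alpha$.

We bound $\Theta(t,p)$ from below by inserting $(x,y)=(X_t,Y_t)$. For $V(t,Y_t)$ we use \eqref{dpp}, and for $U^\delta(t,X_t)$ we use \eqref{iw} with $R=1$. The two running costs differ by at most $C\theta h$ in the mean. By It\^o's formula, the means of the two quadratic terms grow by at most $C\theta h$ and $C\sqrt\eta\,h$. Thus
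\[
\E\big[\Theta(s,p)-\Theta(t,p)\big]\le Ch(\theta+\sqrt\eta+h)+\E\int_s^t\Big[\gamma_\delta^+(r,\bar x)+\Gamma_r\,(1\wedge|X_r-\bar x|)\Big]dr,
\]
where $\Gamma_r$ is an integrable common Lipschitz constant on $B'$ of the functions $\mu_\delta^a(r,\cdot)$, $a\in A_n$.

The point $\bar x$ maximises $w-\frac\eta2|\cdot-p|^2$, where
\[
w(x)=\max_y\Big[V(s,y)-\frac{|x-y|^2}{2\theta}\Big]-U^\delta(s,x).
\]
Since $U$ is semiconcave, Lemma \ref{contact} applies with $\Lambda=\theta^{-1}+K$, for every $\omega$ and independently of $\delta$. We integrate over $p\in B$, sum over the intervals, and let $h\to0$. The term with $\Gamma$ vanishes by dominated convergence, and we arrive at
\[
\E\int_B(V-U^\delta)(s_0,p)\,dp\le C|B|(\theta+\sqrt\eta+\delta)+\Big(1+\frac\Lambda\eta\Big)^d\,\E\int_0^T\!\!\int_{B'}\gamma_\delta^+\,dx\,dr .
\]
As $\delta\to0$, we have $\gamma_\delta\to\min_{a\in A_n}\mu^a$ in $\LL^1$. This minimum tends to zero in $\LL^1$ as $n\to\infty$. Finally we let $\theta,\eta\to0$, and obtain $\E\int_B(V-U)(s_0,p)\,dp\le0$. By Step 1, $U(s_0,\cdot)=V(s_0,\cdot)$ almost surely. The field $\Psi$ is determined by $U$ through the covariations with $W$. So there is at most one solution.

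\medskip\noindent
Step 3) Let $A$ be finite. We derive estimates for the problem with step controls of level $k$.

Let $h=T2^{-k}$, and let $v_i$ be the value function of this problem at time $t_i$. Denote by $X^{a}$ the flow of the action $a$ started at $t_i$, and put
\[
\hat u^a_i=v_{i+1}\circ X^a_{t_{i+1}},\qquad\kappa_i^a=\E_{t_i}\Big[\hat u_i^a+\int_{t_i}^{t_{i+1}}f^a(r,X^a_r)\,dr\Big]-v_i .
\]
By Lemma \ref{value}, $v_i\in\CK$ and $\min_a\kappa_i^a=0$. The energy $\mathcal E$ is bounded on $\CK$. So summing Lemma \ref{energy} over $i$ gives
\begin{equation}\label{sum}
\sum_i\E\Big[\|\hat u_i^a-v_i\|_H^2+\int\kappa_i^a\varrho\,dx\Big]\le C,
\end{equation}
with a constant independent of $k$, $a$ and $A$.

Next we bound $\kappa_i^a$ from above. Drop the time index of the flows, and put $q^{a'}=(\nabla v_{i+1})(X^{a'})$. By semiconcavity, for almost every $x$,
\[
\hat u_i^a-\hat u_i^{a'}\le q^{a'}\cdot(X^a-X^{a'})+\tfrac K2|X^a-X^{a'}|^2 .
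\]
The difference $X^a-X^{a'}$ has conditional mean and conditional second moment at most $Ch$. Also $\E_{t_i}|q^{a'}-\nabla\hat u_i^{a'}|^2\le Ch$. Subtracting $\nabla v_i$ from $q^{a'}$, we find
\[
\kappa_i^a=\max_{a'}(\kappa_i^a-\kappa_i^{a'})\le Ch+C\sqrt h\,\max_{a'}\big(\E_{t_i}|\nabla\hat u_i^{a'}-\nabla v_i|^2\big)^{1/2}.
\]
Define $v^k=v_i$ and $\mu^{a,k}=\kappa_i^a/h$ on $(t_i,t_{i+1}]$. As $A$ is finite, \eqref{sum} shows that $\mu^{a,k}$ is bounded in $\LL^2$, uniformly in $k$.

On the same interval, let $Z^{a,k}$ be the Brownian integrand in the martingale representation of the $H$-valued variable $\hat u_i^a-v_i$. By \eqref{sum}, $\|Z^{a,k}\|_{\HH^1}\le C$. Along a subsequence we have
\[
\mu^{a,k}\rightharpoonup\mu^a\ge0\ \text{ in }\LL^2,\qquad Z^{a,k}\rightharpoonup Z^a\ \text{ in }\HH^1,\qquad\|Z^a\|_{\HH^1}\le C .
\]

By Lemma \ref{value}, the restricted value functions decrease to $V$ at dyadic times. Their expectations are $\frac12$-H\"older on the grids, uniformly in $k$. So for fixed $x$ the convergence in $L^1(\mathbb P)$ is uniform over the grid points. Since $V$ is continuous in $L^1(\mathbb P)$, it has a predictable version, and $v^k\to V$ in $\LL^1$.

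\medskip\noindent
Step 4) We show that $\mu^a$ is the defect of $a$.

Let $\phi\in C_c^\infty$, and let $\zeta$ be a bounded process with $d\zeta=\beta\,dr+\gamma\cdot dW$, where $\beta,\gamma$ are bounded. Put
\[
\chi=\zeta\,\mathcal K\phi+\beta\phi+\sum_l\gamma_l\dv(\sigma_l^a\phi),\qquad\psi_l=\zeta\dv(\sigma^a_l\phi)+\gamma_l\phi .
\]
Then $|\chi|+|\psi|+|\nabla\psi|\le C\varrho$. In this step constants may depend on $\phi$ and $\zeta$. We claim that, for dyadic $s<t$,
\begin{equation}\label{weak}
\E\big[\zeta_t\la V(t),\phi\ra-\zeta_s\la V(s),\phi\ra\big]=\E\int_s^t\Big[\zeta\la\mu^a-f^a,\phi\ra+\la V,\chi\ra+\la Z^a,\psi\ra\Big]dr .
\end{equation}

Consider one interval $[t_i,t_{i+1}]$. By \eqref{transport}, the process $\Xi_r=\zeta_r\phi(X^a_r)J_r$ satisfies
\[
d\Xi_r=J_r\,\chi_r(X^a_r)\,dr+J_r\,\psi_r(X^a_r)\cdot dW_r .
\]
A change of variables gives $\zeta_{t_{i+1}}\la v_{i+1},\phi\ra=\int\hat u_i^a\,\Xi_{t_{i+1}}dx$. Hence
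\begin{align*}
\E\big[\zeta_{t_{i+1}}\la v_{i+1},\phi\ra-\zeta_{t_i}\la v_i,\phi\ra\big]
&=\E\Big[\zeta_{t_i}\Big\la\kappa_i^a-\int_{t_i}^{t_{i+1}}f^a(r,X_r^a)\,dr,\phi\Big\ra\Big]\\
&\quad+\E\int_{t_i}^{t_{i+1}}\!\!\int\big[\hat u_i^a\,\chi_r(X_r^a)+Z_r^{a,k}\cdot\psi_r(X_r^a)\big]J_r\,dx\,dr .
\end{align*}
Put $e_i^2=\E\|\hat u_i^a-v_i\|_H^2$. Using \eqref{mom}, we make four replacements on the right.
\begin{itemize}
\item Replacing $\zeta_{t_i}\kappa_i^a$ by $\int\zeta_r\mu^{a,k}_r\,dr$ costs $Ch\,\E\int\kappa_i^a\varrho\,dx$, because $\E_{t_i}\zeta_r=\zeta_{t_i}+O(h)$.
\item Replacing $\zeta_{t_i}f^a(r,X^a_r)$ by $\zeta_rf^a(r,x)$ costs $Ch^{3/2}$.
\item Replacing $\hat u_i^a$ by $v_i(X^a_r)$ costs $Ch(e_i+\sqrt h)$. The resulting $x$-integral equals $\la v_i,\chi_r\ra$.
\item Replacing $\psi_r(X^a_r)J_r$ by $\psi_r$ costs $Che_i$.
\end{itemize}
By \eqref{sum} we have $h\sum_ie_i\le C\sqrt h$, so the total error over all intervals is $O(\sqrt h)$. Summing over $i$ and letting $k\to\infty$ proves \eqref{weak}.

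Put $\Psi^a=Z^a-(\sigma^a)^\top\nabla V\in\LL^2$. Integration by parts shows that
\[
\la V,\chi\ra+\la Z^a,\psi\ra=-\zeta\la L^a(V,\Psi^a),\phi\ra+\beta\la V,\phi\ra+\gamma\cdot\la\Psi^a,\phi\ra .
\]
By continuity in $L^1$, \eqref{weak} holds for all $s<t$. Take for $\zeta$ the indicator of a set in $\F_s$. It follows that the process $M^\phi$ of Definition \ref{sol}, formed with $(V,\Psi^a,\mu^a)$, is a martingale. So $\la V,\phi\ra$ has a c\`adl\`ag modification. Using countably many $\phi$ and the uniform Lipschitz bound, we obtain a modification of $V$ in $\mathbb S$.

Now take for $\zeta$ stopped integrals $\int\gamma\cdot dW$, and compare \eqref{weak} with the product rule. This gives $[M^\phi,W]=\int\la\Psi^a,\phi\ra\,dr$. The left side equals $[\la V,\phi\ra,W]$, so $\Psi:=\Psi^a$ does not depend on $a$. Thus $\mu^a$ is the defect of $a$ for the pair $(V,\Psi)$.

\medskip\noindent
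Step 5) Let $A$ be general. We show that if all $a\in A_\infty$ have nonnegative defects for $(V,\Psi)$, then $\ell:=1\wedge\inf_{a\in A_\infty}\mu^a$ vanishes.

Fix $\varepsilon\in(0,1)$. Divide $[0,T]$ into intervals of length $h\le1$, and put $\delta=\sqrt{\varepsilon h}$. Let $F=(\nabla V,\Psi,\ell)\in\LL^2$ and
\[
O_h(r,x)=h^{-d/2}\int e^{-|x-y|/\sqrt h}\,|F(r,y)-F(r,x)|\,dy .
\]
By Minkowski's inequality and the continuity of translations, $O_h\to0$ in $\LL^2$. We have $(\mu^a)^\delta\ge\ell^\delta$. Apply \eqref{comm} at a point $z$, with the constant vector $c=(\nabla V,\Psi)(r,x)$. This gives, for all $z$,
\begin{equation}\label{low}
\mu_\delta^a(r,z)\ge\ell(r,x)-C\delta-C\varepsilon^{-d/2}e^{|z-x|/\sqrt h}\,O_h(r,x).
\end{equation}
It holds first for $a\in A_\infty$, and then for all $a\in A$ by continuity.

Let $[s,t]$ be one of the intervals, and start $X$ from $x$ under any control. Semiconcavity gives $V^\delta\le V+C\delta^2$. From \eqref{iw} with $R=1$, \eqref{low} and \eqref{mom}, we obtain
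\begin{align*}
\int_s^t\Big[\E\ell(r,x)-C\delta&-C\varepsilon^{-d/2}\big(\E\,O_h(r,x)^2\big)^{1/2}\Big]dr\\
&\le\E\Big[V(t,X_t)+\int_s^tf(r,X_r,\alpha_r)\,dr-V^\delta(s,x)\Big]+C\delta^2+Ch^2 .
\end{align*}
The left side does not depend on the control. By \eqref{dpp}, the infimum of the right side over all controls is $\E(V-V^\delta)(s,x)+C\delta^2+Ch^2$. Moreover,
\[
\int(V-V^\delta)\varrho\,dx=\int V(\varrho-\varrho^\delta)\,dx\le C\delta^2 .
\]
Integrating against $\varrho$ and summing over the $T/h$ intervals, we get
\[
\|\ell\|_{\LL^1}\le C(\varepsilon+\delta+h)+C\varepsilon^{-d/2}\|O_h\|_{\LL^2}.
\]
Let $h\to0$ and then $\varepsilon\to0$. This gives $\ell=0$. Together with Steps 3 and 4, it proves assertions 1 and 2 for finite $A$.

\medskip\noindent
Step 6) We pass to a compact action set.

Let $(V_n,\Psi_n)$ be the solution for the action set $A_n$, with defects $\mu_n^a$ and fields $Z_n^a$. By Lemma \ref{value}, $V_n\downarrow V$. By Step 3, $\|Z^a_n\|_{\HH^1}\le C$ for all $n$ and all $a\in A_n$. We claim that, for fixed $a\in A_\infty$, the sequence $\mu_n^a$ is uniformly integrable.

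Let $a,a'\in A_n$ and $\Sigma=\sigma^{a'}-\sigma^a$. The drift of $V_n$ does not depend on the action, and $Z_n^{a'}-Z_n^a=\Sigma^\top\nabla V_n$. Therefore, in the sense of distributions,
\begin{align*}
\mu_n^{a'}-\mu_n^a&=\sum_l\Big[\Sigma_l\cdot\nabla Z^a_{n,l}+\tfrac12\Sigma_l^\top\nabla^2V_n\,\Sigma_l\Big]+O(1),\\
\nabla^2V_n\,\Sigma_l&=\nabla\big(Z^{a'}_{n,l}-Z^a_{n,l}\big)+O(1),
\end{align*}
where $O(1)$ denotes functions bounded by $C$. In particular, the measures $\nabla^2V_n\Sigma_l$ are absolutely continuous. Let $\mathfrak h_n$ be the density of the absolutely continuous part of $|\nabla^2V_n|$. We obtain the two bounds
\begin{align*}
|\mu_n^{a'}-\mu_n^a|&\le C\big(1+|\nabla Z_n^a|+|\nabla Z_n^{a'}|\big),\\
|\mu_n^{a'}-\mu_n^a|&\le C\big(1+|\nabla Z_n^a|\big)+C|\Sigma|^2\,\mathfrak h_n .
\end{align*}

Given $\varepsilon>0$, use (A4) to choose $j$ with two properties: $a\in A_j$, and every $a'\in A$ has a partner $a''\in A_j$ with $\sup|\sigma^{a'}-\sigma^{a''}|\le\varepsilon$. Apply the first bound to $(a,a'')$ and the second to $(a'',a')$. For $n\ge j$ this gives
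\[
0\le\mu_n^a=\max_{a'\in A_n}(\mu_n^a-\mu_n^{a'})\le C\Big(1+\max_{a''\in A_j}|\nabla Z_n^{a''}|\Big)+C\varepsilon^2\,\mathfrak h_n .
\]
The first term on the right is bounded in $\LL^2$, uniformly in $n$. By \eqref{mass}, the second has $\LL^1$-norm at most $C\varepsilon^2$. This proves the claim.

Along a diagonal subsequence, $\mu_n^a\rightharpoonup\mu^a\ge0$ in $\LL^1$ and $Z_n^a\rightharpoonup Z^a$ in $\HH^1$, for every $a\in A_\infty$. The identity \eqref{weak} passes to the limit. The last part of Step 4 then yields $\Psi$ and shows that the $\mu^a$ are the defects. By Step 5, $(V,\Psi)$ is a solution. This proves assertion 1, and assertion 2 for $a\in A_\infty$. The pair $(V,\Psi)$ does not depend on the dense sequence, and any given action may be included in that sequence. So assertion 2 holds for all $a$.

\medskip\noindent
Step 7) We prove assertion 3.

Let $(\F'_t)$ be the filtration generated by $W'$ and $\tilde N$. For a finite action set, the recursion
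\[
v_i=\min_a\E_{t_i}\Big[v_{i+1}(X^a_{t_{i+1}})+\int_{t_i}^{t_{i+1}}f^a(r,X^a_r)\,dr\Big]
\]
involves only $\F'_T$ and the increments of $W''$ after $t_i$. By backward induction, $v_i$ is $\F'_{t_i}$-measurable. Passing to the limits, we see that $V$ is $(\F'_t)$-adapted. So $V$ is independent of $W''$, and the components of $\Psi$ belonging to $W''$ vanish.

By assertion 2, the fields $\sigma''(c_0)^\top\nabla V$ and $(\sigma^{c_i}-\sigma^{c_0})^\top\nabla V$ now lie in $\HH^1$. Let $S$ be the matrix obtained by placing $\sigma''(c_0)$ and the differences $\sigma^{c_i}-\sigma^{c_0}$ side by side. Then $S^\top\nabla V\in\HH^1$. By (A5), the matrix $(SS^\top)^{-1}S$ is bounded and Lipschitz in $x$. Hence
\[
\nabla V=(SS^\top)^{-1}S\,S^\top\nabla V\in\HH^1,\qquad\Psi=Z^{c_0}-(\sigma^{c_0})^\top\nabla V\in\HH^1 .
\]
It follows that $\mathcal H\in\LL^2$, and that the drift of $V$ is $-\mathcal H$. So $V(t)+\int_0^t\mathcal H\,dr$ is a square integrable martingale with values in $L^2(\varrho\,dx)$. Its martingale representation is \eqref{strong}.
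\end{proof}

Conversely, any $(V,\Psi)\in(\mathbb S\cap\HH^2)\times\HH^1$ that satisfies \eqref{strong} is a solution in the sense of Definition \ref{sol}. So the strong solution is unique in this class.

No smoothness in $\omega$ has been used so far. If the data do have some, the trace interpretation of the integrand, established in \cite{DI} for time delayed BSDE, extends to \eqref{hjb}. Let $\Omega$ be the product of the canonical spaces of the two noises, and let $D$ be the Malliavin derivative with respect to $W$. For $k\in L^2([0,T];\R^m)$, let $\mathcal T_k$ be the shift of $W$ by $\int_0^\cdot k(r)\,dr$.

\begin{cor}
Assume (A1)--(A5). Suppose that composition with $\mathcal T_k$ changes $b,\sigma,f,g$ by at most $K\|k\|_{L^1}$, uniformly in all their arguments. Then $V(t,x)$ is Malliavin differentiable, $|D_sV(t,x)|\le C$, and
\[
\Psi(s,x)=\lim_{n\to\infty}\E_s\big[D_sV(\lceil s\rceil_n,x)\big]\qquad\text{in }\LL^2,
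\]
where $\lceil s\rceil_n$ is the first point of the grid $T2^{-n}\mathbb N$ with $\lceil s\rceil_n\ge s$. In particular, $\Psi$ is bounded.
\end{cor}

\begin{proof}
Let $k$ vanish after $t$. Then $\mathcal T_k$ commutes with $\E_t$ and with stochastic integration over $[t,T]$, and it permutes the controls. So $V(t,x)\circ\mathcal T_k$ is the value function for the shifted data. Gronwall's lemma gives
\[
|V(t,x)\circ\mathcal T_k-V(t,x)|\le C\|k\|_{L^1}.
\]
Since $V(t,x)$ is $\F_t$-measurable, this holds for all $k$.

By \cite{ES}, a square integrable Wiener functional which is Lipschitz along Cameron--Martin shifts is Malliavin differentiable, and its derivative is the limit of the difference quotients. We apply this with the jump coordinate fixed, and obtain $|D_sV(t,x)|\le C$.

Let $(t_i)$ be the grid of mesh $T2^{-n}$. By the Clark--Ocone formula, the Brownian integrand of $V(t_{i+1},x)$ is $\E_s[D_sV(t_{i+1},x)]$. By \eqref{strong}, on $(t_i,t_{i+1}]$ it differs from $\Psi$ by the Brownian integrand of $-\int_{t_i}^{t_{i+1}}\mathcal H\,dr$. Summing over $i$, the squared $\LL^2$-distance is at most $T2^{-n}\|\mathcal H\|^2_{\LL^2}$.
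\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{CS} P.~Cardaliaguet, P.~E.~Souganidis, On first order mean field game systems with a common noise, \emph{Ann. Appl. Probab.} 32 (2022).

\bibitem{DI} {\L}.~Delong, P.~Imkeller, On Malliavin's differentiability of BSDEs with time delayed generators driven by Brownian motions and Poisson random measures, \emph{Stochastic Process. Appl.} 120 (2010), 1748--1775.

\bibitem{DL} R.~J.~DiPerna, P.-L.~Lions, Ordinary differential equations, transport theory and Sobolev spaces, \emph{Invent. Math.} 98 (1989), 511--547.

\bibitem{DTZ} K.~Du, S.~Tang, Q.~Zhang, $W^{m,p}$-solution ($p\ge2$) of linear degenerate backward stochastic partial differential equations in the whole space, \emph{J. Differential Equations} 254 (2013).

\bibitem{ES} O.~Enchev, D.~W.~Stroock, Rademacher's theorem for Wiener functionals, \emph{Ann. Probab.} 21 (1993), 25--33.

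\bibitem{HMY} Y.~Hu, J.~Ma, J.~Yong, On semi-linear degenerate backward stochastic partial differential equations, \emph{Probab. Theory Related Fields} 123 (2002), 381--411.

\bibitem{J} R.~Jensen, The maximum principle for viscosity solutions of fully nonlinear second order partial differential equations, \emph{Arch. Rational Mech. Anal.} 101 (1988), 1--27.

\bibitem{Kr} N.~V.~Krylov, \emph{Controlled Diffusion Processes}, Springer, 1980.

\bibitem{Kr2} N.~V.~Krylov, On the It\^o--Wentzell formula for distribution-valued processes and related topics, \emph{Probab. Theory Related Fields} 150 (2011), 295--319.

\bibitem{Ku} H.~Kunita, \emph{Stochastic Flows and Stochastic Differential Equations}, Cambridge University Press, 1990.

\bibitem{L1} P.-L.~Lions, \emph{Generalized Solutions of Hamilton--Jacobi Equations}, Pitman, 1982.

\bibitem{L2} P.-L.~Lions, Optimal control of diffusion processes and Hamilton--Jacobi--Bellman equations III: regularity of the optimal cost function, in \emph{Nonlinear Partial Differential Equations and their Applications, Coll\`ege de France Seminar V}, Pitman, 1983.

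\bibitem{MDST} Q.~Meng, Y.~Dong, Y.~Shen, S.~Tang, Optimal controls of stochastic differential equations with jumps and random coefficients: stochastic Hamilton--Jacobi--Bellman equations with jumps, \emph{Appl. Math. Optim.} 87 (2023).

\bibitem{MQ} H.~U.~Molla, J.~Qiu, A policy iteration scheme for semilinear stochastic Hamilton--Jacobi--Bellman equations with exponential convergence, arXiv:2607.29024 (2026).

\bibitem{P1} S.~Peng, Stochastic Hamilton--Jacobi--Bellman equations, \emph{SIAM J. Control Optim.} 30 (1992), 284--304.

\bibitem{P2} S.~Peng, Open problems on backward stochastic differential equations, in \emph{Control of Distributed Parameter and Stochastic Systems}, Kluwer, 1999, 265--273.

\bibitem{P3} S.~Peng, Backward stochastic differential equation, nonlinear expectation and their applications, in \emph{Proceedings of the International Congress of Mathematicians}, Hyderabad, 2010, Vol.~I, 393--432.

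\bibitem{Q1} J.~Qiu, Weak solution for a class of fully nonlinear stochastic Hamilton--Jacobi--Bellman equations, \emph{Stochastic Process. Appl.} 127 (2017), 1926--1959.

\bibitem{Q2} J.~Qiu, Viscosity solutions of stochastic Hamilton--Jacobi--Bellman equations, \emph{SIAM J. Control Optim.} 56 (2018), 3708--3730.

\bibitem{T} S.~Tang, Semi-linear systems of backward stochastic partial differential equations in $\R^n$, \emph{Chinese Ann. Math. Ser. B} 26 (2005), 437--456.

\bibitem{Z} J.~Zhou, Viscosity solutions to second order path-dependent Hamilton--Jacobi--Bellman equations and applications, \emph{Ann. Appl. Probab.} 33 (2023).

\end{thebibliography}

\end{document}
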